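\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fE}{\mathfrak{E}}
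\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\Aff}{\mathit{Aff}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Scat}{Scat}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The domain of convergence of the mirror to a $K3$ surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The construction of Kontsevich--Soibelman and Gross--Siebert turns an integral affine sphere with $24$ focus-focus singularities into a formal family of polarised $K3$ surfaces, equipped with a basis of theta functions. Convergence of theta functions has been studied for the mirror to a rational elliptic surface, as a first step towards the type II boundary of the moduli of $K3$ surfaces.

We treat the $K3$ family itself and find the exact domain of convergence of its theta functions. In terms of the mirror K\"ahler class $\omega$ it is the part of the positive cone where $\omega^2/2>24\,\zeta(2)$. At every point of this domain the theta functions are a basis of the homogeneous coordinate ring of the $K3$ surface with the corresponding period. The domain contains a punctured neighbourhood of every type II boundary component adjacent to the cusp. The proof bounds broken lines by a convex function on the sphere, which we construct by showing that each singularity uses up Monge--Amp\`ere mass $\pi^2/6$ and that scattering uses up no more.
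\end{abstract}

\section*{Introduction}

A mirror family in the Gross--Siebert program starts life as a collection of formal power series. The construction of~\cite{KS} and~\cite{GS} takes an affine manifold with singularities and adds walls to it one order at a time. By~\cite{GHK} and~\cite{GHS} the resulting family carries theta functions, whose expansions and products are sums over broken lines. For a Looijenga pair whose boundary supports an ample divisor the products are finite sums. When they are infinite one wants to know for which values of the parameters they describe a complex variety.

The simplest infinite case is that of a rational elliptic surface. Barrott~\cite{Barrott} studied an $I_4$ fibre and showed that the equations of the mirror converge near the origin. Mizuno~\cite{Mizuno} has recently proved convergence for all Looijenga pairs with nef boundary of square zero, for every value of the modulus of the mirror elliptic curve. Barrott's motivation came from $K3$ surfaces. Two rational surfaces form the central fibre of a type II degeneration, and he hoped to carry out the mirror construction there and then spread it over the moduli space.

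For $K3$ surfaces much less is known. The affine manifold is compact, walls may return to the same region infinitely often, and there is no height function limiting the bends of a broken line. Ruddat and Siebert~\cite{RS} proved that the formal family is isomorphic to the completion of an analytic family near the cusp. Their theorem does not say that the theta functions converge, nor how large the neighbourhood is. We answer both questions.

Let $(B,\cP,\varphi)$ be a tropical $K3$ surface, as in Definition~\ref{def:K3}. It determines a lattice $N$ of signature $(1,18)$ and a class $\lambda\in N$ of positive square. The structure constants of the theta functions are formal sums of monomials $e^{\beta(\tau)}$, where $\beta\in N^\vee$ and $\tau\in N_\CC$. Put
\[
\cK=\{\omega\in N_\RR \mid \omega\cdot\lambda>0,\ \omega^2>8\pi^2\},\qquad \cT=\cK+iN_\RR .
\]

\begin{maintheorem}[Convergence of the $K3$ mirror]
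\leavevmode
\begin{enumerate}
\item All structure constants converge absolutely and locally uniformly on $\cT$.
\item For every $\tau\in\cT$ the algebra they define is $\bigoplus_k H^0(X_\tau,L^k)$. Here $X_\tau$ is a $K3$ surface with at worst rational double points, $L$ is ample, and the period of $X_\tau$ in tube domain coordinates is $\tau/2\pi i$, up to a fixed real translation.
\item Fix $k\geq3$ and expand the theta functions of degree $k$ in broken lines ending at a generic point of $B$. The interior of the common domain of convergence of these series, in all their variables, projects exactly onto $\cT$.
\end{enumerate}
\end{maintheorem}

Thus the domain depends only on the lattice and its positive cone. It crosses all the walls of $(-2)$-classes in $N$, and it reaches the type II boundary for every modulus of the double curve (Corollary~\ref{cor:typeII}). The inequality reads $(\omega/2\pi)^2>2$, which is also the condition under which Bridgeland's construction of stability conditions on a $K3$ surface works for every $B$-field~\cite[Lemma 6.2]{Bridgeland}. Part (3) concerns the theta functions. We do not claim that each individual structure constant is singular on the boundary.

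We begin by recalling the construction. We then introduce barriers. These are convex functions on $B$ which bend across each wall by at least the logarithm of the wall function, evaluated at their own gradient. A barrier turns the weights of broken lines, read backwards, into probabilities. This bounds their sum without any enumeration of curves.

Most of the work lies in showing that barriers exist. A convex function of class $\omega$ has Monge--Amp\`ere mass $\omega^2/2$. The mass needed along a wall is a difference of dilogarithms. We show that at a collision of walls these dilogarithms balance, by reducing to the pentagon. Only a contribution of $\pi^2/6$ from each singular point is left over. As long as $\omega^2/2>24\cdot\pi^2/6$ there is mass to spare, and we use it to deform the barrier. Having proved convergence we identify the surfaces through their periods. Finally we show that the spare mass is the area of a sphere in the real locus, whose collapse marks the boundary of the domain.

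Several ideas are borrowed. That a focus-focus point removes area $\zeta(2)$ from the positive real locus was found by Abouzaid, Ganatra, Iritani and Sheridan~\cite{AGIS}, in an asymptotic calculation of periods. The reduction to pentagons adapts the perturbation and change of lattice tricks of~\cite{GPS} and~\cite[Appendix C]{GHKK}. Piecewise linear functions which are convex along broken lines appear in~\cite{GHKK}. The continuity argument is in the spirit of~\cite{DP}, and patching by maxima goes back to~\cite{Richberg}.

Throughout we write
\[
\ell(y)=\log(1+e^y),\qquad \Phi(y)=\int_{-\infty}^y\ell=-\mathrm{Li}_2(-e^y).
\]
The function $\ell$ is positive, increasing, strictly convex and $1$-Lipschitz, and
\[
\ell(y)-\ell(-y)=y,\qquad \Phi(y)+\Phi(-y)=\frac{y^2}{2}+\frac{\pi^2}{6}. \tag{$*$}
\]
The support function of a compact convex set $P$ is $h_P$. For a locally convex function $c$ we write $\partial c(q)$ for the set of affine germs supporting $c$ at $q$, or for the set of their gradients.

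\section{The Gross--Siebert construction for $K3$ surfaces}

The material of this section comes from~\cite{KS}, \cite{GS}, \cite[Chapter 6]{Gross} and~\cite{GHS}. We phrase it so that a monomial can be evaluated on the tangent plane of a convex function.

\begin{definition}\label{def:K3}
A \emph{tropical $K3$ surface} $(B,\cP,\varphi)$ consists of the following data.
\begin{itemize}
\item An oriented two-sphere $B$ with a decomposition $\cP$ into lattice polygons.
\item A compatible integral affine structure on $B_0=B\setminus\Delta$, where $\Delta$ consists of $24$ irrational points lying on distinct edges. Each $s\in\Delta$ is a focus-focus point. This means that there are coordinates $(u,v)$ centred at $s$, with the edge given by $v=0$, such that up to translation $(u,v)$ is an integral affine chart away from the half edge $u\geq0$, and $(u+\max(v,0),v)$ is one away from the half edge $u\leq0$. We call $(u,v)$ the \emph{cut chart}.
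\item A strictly convex multivalued integral piecewise affine function $\varphi$, represented near each $s$ by a positive multiple of $\max(v,0)$.
\end{itemize}
\end{definition}

The standard example is the boundary of the Newton polytope of a quartic surface, cut into unit triangles. We write $\Lambda$ for the local system of integral tangent vectors on $B_0$, and $\wedge$ for the determinant on it.

\begin{construction}[Parameters and monomials]
Let $\Aff$ be the sheaf of continuous functions on $B$ which are integral affine on $B_0$. Near $s\in\Delta$ these are the functions $av+b$. Put $N=H^1(B,\Aff)$. Cover $B$ by finitely many small charts and cut charts $U_i$. Choose cocycles representing a basis of $N$, and extend linearly to get cocycles $a_{ij}(\omega)$ for $\omega\in N_\RR$. A \emph{function of class $\omega$} is a collection $c=(c_i)$ of functions on the $U_i$ with $c_i-c_j=a_{ij}(\omega)$. In particular $\varphi$ is a function of some class $\lambda\in N$. When we evaluate such a function at a point we use a chart fixed for that point.

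Let $\iota:B_0\to B$ be the inclusion. The lattice $H^1(B,\iota_*\Lambda^\vee)$ has signature $(2,18)$, and $N$ is the orthogonal complement of the radiance obstruction, which has positive square; see~\cite{KS,Ruddat}. In de Rham terms the cup product is
\begin{equation}\label{eq:square}
\frac{\omega^2}{2}=\int_{B_0}\det\Hess c ,
\end{equation}
for any smooth $c$ of class $\omega$ which vanishes near $\Delta$ in the chosen cut charts. The form on $N$ has signature $(1,18)$ and $\lambda^2>0$. Hence $\cK$ is convex.

A \emph{jet} at $Q\in B_0$ consists of a class $\omega\in N_\RR$ and a germ $\xi$ of an affine function of class $\omega$. We denote it simply by $\xi$. Jets form a local system of real vector spaces with a lattice. An \emph{exponent} is an integral linear function $\gamma$ on jets. The corresponding monomial is the function $z^\gamma=e^{\gamma}$ on complex jets. On jets with $\omega=0$ we can write
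\[
\gamma(\xi)=k\,\xi(Q)+d\xi(m).
\]
We call $k$ the \emph{degree} of $\gamma$ and $m=m_Q(\gamma)$ its \emph{slope}. In degree zero the slope is a locally constant section $m(\gamma)$ of $\Lambda$. The exponents of degree and slope zero form $N^\vee$. A point $p\in B(\frac1k\ZZ)$ gives the exponent $\gamma_p(\xi)=k\,\xi(p)$ of degree $k$, whose slope at a nearby point $Q$ is $k(p-Q)$.
\end{construction}

A \emph{wall} is a straight path carrying a weight $w>0$ and an exponent $\gamma$ of degree zero and slope $m\neq0$. It travels in the direction $-m$. Crossing it acts on monomials by
\[
z^\delta\longmapsto z^\delta(1+z^\gamma)^{\pm w\,m\wedge m_Q(\delta)},
\]
where the power is positive if $-m_Q(\delta)$ points in the direction of crossing. The wall is \emph{integral} if this power is an integer for every exponent $\delta$.

Let $I$ be a finite collection of walls arriving at a point, with exponents $\gamma_i$, and treat the $z^{\gamma_i}$ as independent variables. The lemma of Kontsevich and Soibelman gives a unique collection $\Scat(I)$ of walls leaving the point, with exponents $\sum d_i\gamma_i$ for $d_i\in\NN$, such that crossing all the walls around a loop acts trivially. We call $\sum d_i$ the \emph{complexity} of such a wall. The walls of complexity one are the continuations of those in $I$.

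A priori the weights in $\Scat(I)$ could be negative. If $I$ is integral then they are not, by~\cite[Proposition C.13]{GHKK}. Moreover $\Scat(I)$ is then integral. Indeed, by induction on the complexity, the new powers are the leading coefficients of an automorphism with integer coefficients. For collections of walls we write $O\subset O'$ if $O$ is obtained from $O'$ by deleting walls or lowering weights.

\begin{construction}[The scattering diagram]
Two integral walls of weight one leave each $s\in\Delta$ along its edge. The one on $u<0$ has exponent $\xi\mapsto\partial_u\xi$, and the one on $u>0$ has exponent $\xi\mapsto-\partial_u\xi$. The diagram $\fD$ is generated from these $48$ initial walls by repeatedly applying $\Scat$ wherever walls meet. A wall running along the edge through $s$ continues through $s$. All other walls miss $s$, because they lie on rational lines.

The \emph{order} of a wall is $-\gamma(\xi)$, where $\xi$ is the jet of $\varphi$ along the wall. It is a non-negative integer which does not decrease as the wall travels. The part $\fD_d$ of order at most $d$ is a finite graph with finitely many walls on each edge~\cite{GS}, \cite[Chapter 6]{Gross}. A wall of order at most $d$ is produced only by walls of order at most $d$. So at each vertex of $\fD_d$ in $B_0$, the incoming walls $I$ and the outgoing walls $O$ satisfy $O\subset\Scat(I)$.
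\end{construction}

\begin{definition}
Let $p\in B(\frac1k\ZZ)$. A \emph{broken line} $\fb$ from $p$ to $Q$ is a piecewise straight path in $B_0$. Each segment carries an exponent $\gamma$ of degree $k$ and runs in the direction opposite to its slope. The first segment carries $\gamma_p$. At a bend $x$ the path crosses walls $(\gamma_j,w_j)$ transversally, and $\gamma$ is replaced by $\gamma+\sum n_j\gamma_j$ for a choice of $n_j\in\NN$, almost all zero. The bend has multiplicity
\[
\prod_j\binom{N_j}{n_j},\qquad N_j=w_j\,|m(\gamma_j)\wedge m_x(\gamma)| .
\]
We write $a_\fb$ for the product of the multiplicities and $\gamma_\fb$ for the last exponent.
\end{definition}

These are the jagged paths of~\cite{GHS}. A point $Q$ is \emph{generic} if it avoids a certain countable union of lines, which includes all rational lines. Broken lines ending at a generic point meet no vertex of any $\fD_d$ after leaving $p$. For generic $Q$ put
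\[
\vartheta_p^Q=\sum_{\fb:\,p\to Q}a_\fb z^{\gamma_\fb}.
\]
For each rational point $r$ choose generic points tending to $r$ along a line of irrational slope. The coefficients of $\vartheta_p^Q$ stabilise along this sequence, and we call the limit $\vartheta_p^r$. For $p,q,r$ of degrees $k,l,k+l$, let $\alpha_{pq}^r$ be the coefficient of $z^{\gamma_r}$ in $\vartheta_p^r\vartheta_q^r$. It is a series in the monomials of $N^\vee$ with non-negative coefficients.

By~\cite[\S\S3--5]{GHS} the rule $\vartheta_p\vartheta_q=\sum_r\alpha_{pq}^r\vartheta_r$ defines a commutative associative graded algebra $\cR$. Each map $\vartheta_p\mapsto\vartheta_p^Q$ is a homomorphism. For $p$ and $r$ of the same degree,
\begin{equation}\label{eq:dual}
\text{the coefficient of $z^{\gamma_r}$ in $\vartheta_p^r$ is $1$ if $p=r$, and $0$ otherwise.}
\end{equation}

\section{Barriers}

We will need to move walls around, so we allow a wider class of objects. A \emph{diagram} in the plane or in $B$ is a finite graph with straight edges, each carrying finitely many walls parallel to it. Their exponents may be real linear functions, and no relation is imposed at the vertices. A diagram in $B$ must agree with some $\fD_d$ near $\Delta$.

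Choose real affine coordinates $(u,v)$ of determinant one in which an edge $\fe$ lies on $v=0$. Its walls have slopes $(m_j,0)$. Their exponents $\gamma_j(\xi)$ depend only on $\omega$ and on $y=\partial_u\xi$. Define the \emph{required jump} by
\[
\kappa_\fe=\sum_j w_j|m_j|\,\ell(\gamma_j).
\]
It is a convex function of $(\omega,y)$. For fixed $\omega$ and an interval $J$ of values of $y$ we have
\begin{equation}\label{eq:flux}
\int_J\kappa_\fe\,dy=\sum_jw_j\Big(\Phi(\max_J\gamma_j)-\Phi(\min_J\gamma_j)\Big).
\end{equation}

\begin{definition}
A \emph{barrier} of class $\omega$ for a diagram is a continuous function $c$ of class $\omega$, locally convex away from $\Delta$, with the following property. For each interior point $q$ of an edge $\fe$ there is a jet $\xi$ with
\[
c\geq\xi+\tfrac12\kappa_\fe(\xi)\,|v|
\]
near $q$, and with equality at $q$. Equivalently $\partial c(q)$ contains a segment on which $y$ is constant and which has length $\kappa_\fe(y)$. A barrier for $\fD$ is a function which is a barrier for every $\fD_d$.
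\end{definition}

\begin{lemma}[Barriers do not see the singularities]\label{lem:cut}
Near $s\in\Delta$, barriers are the same as barriers in the cut chart for the plane diagram in which the two initial walls are replaced by one wall of exponent $\partial_u\xi$ passing straight through $s$.
\end{lemma}

\begin{proof}
On $u<0$ the two conditions are identical. On $u>0$, passing from the affine chart to the cut chart adds $y\max(v,0)$ to a supporting function, so it adds $y$ to the jump. By $(*)$ this is exactly the change from $\ell(-y)$ to $\ell(y)$. As for convexity, in both descriptions the function is convex on each side of $v=0$. It also has a local supporting plane at every point of this line other than $s$. Such a continuous function is convex.
\end{proof}

From now on we use this description near $\Delta$, unless we say otherwise.

\begin{lemma}[Operations on barriers]\label{lem:tools}
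\leavevmode
\begin{enumerate}
\item Barriers for a given diagram are closed under convex combinations and uniform limits, where the class may vary. They are closed under maxima when the class is fixed.
\item Barriers on $B$ whose classes lie in a compact set are uniformly Lipschitz on compact subsets of the charts, with a constant independent of the diagram.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from the convexity and continuity of $\kappa_\fe$, and from the fact that limits of supporting jets are supporting jets.

For the second, choose continuous reference functions $c^\omega$ depending linearly on $\omega$. Add a constant to a barrier $c$ so that $\max(c-c^\omega)=0$. Then $c$ is convex in each chart, uniformly bounded above, and uniformly bounded below at one point. A convex function on a disc which is bounded above, and bounded below at a point of a smaller disc, is bounded and Lipschitz on that smaller disc with uniform constants. The bound passes from chart to chart because $B$ is connected.
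\end{proof}

\section{Resolving the joints}

The \emph{joint} of a diagram at a point is the cone formed by the incoming walls $I$ and outgoing walls $O$ there. Fix $\omega$ and a chart, so that exponents become affine functions on the plane of gradients. A non-empty compact convex set $P$ in this plane is \emph{admissible} if $h_P$ is a barrier for the joint. Explicitly, for each ray of the joint, the face of $P$ with that outer normal must be at least as long as the required jump. An incoming exponent takes the value $\max_P\gamma$ on its face, and an outgoing one takes the value $\min_P\gamma$.

If $c$ is a barrier then $\partial c(Q)$ is admissible, as we see by letting $q$ tend to $Q$ along each edge. We call an admissible set \emph{tight} if no admissible set lies in its interior. Suppose that $P$ and $P'$ are admissible and that $P'$ lies in the interior of $P$. Then $(P+P')/2$ also lies in the interior of $P$. It is \emph{strictly admissible}, meaning that all the inequalities are strict, because $\ell$ is strictly convex.

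\begin{definition}
The \emph{corrected area} of $P$ is
\[
A(P)=\area(P)-\sum_{I}w\,\Phi(\max_P\gamma)+\sum_{O}w\,\Phi(\min_P\gamma).
\]
The \emph{$R$-defect} of the joint is the supremum of $\max(A(P),0)$ over $|\omega|\leq R$ and tight sets $P$ in the ball of radius $R$, or zero if there are none. The $R$-defect of a diagram is the sum of the $R$-defects at its vertices.
\end{definition}

We can compute the defect for two kinds of joint.

\begin{lemma}[Straight joints have no defect]\label{lem:straight}
A joint contained in a line, with $O\subset I$, has defect zero. If a sequence of joints with a fixed number of walls converges to a joint contained in a line with $O=I$, then their $R$-defects tend to zero for each $R$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the required jump for an edge carrying all the walls of $I$. Since $\Phi\geq0$, equation~\eqref{eq:flux} gives
\[
A(P)\leq\area(P)-\int_{y(P)}\kappa\,dy .
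\]
If $A(P)>0$, the interior of $P$ therefore contains a segment $Z$ at some level $y_0$ whose length exceeds $\kappa(y_0)$. Each of the two rays carries a subcollection of $I$, so $Z$ is admissible and $P$ is not tight.

For the second statement suppose that tight sets $P_n$ have corrected area at least $\epsilon>0$. Pass to a subsequence so that the classes converge and $P_n\to P$. Then $A(P)\geq\epsilon$, and we obtain $Z$ as above, of length $\rho\kappa(y_0)$ with $\rho>1$. For each ray of the $n$th joint take an edge vector with that outer normal, of $\rho$ times the length required at the midpoint of $Z$. The sum of these vectors tends to zero. Add one more vector to make the sum vanish. These are then the edges of convex polygons $Z_n$, which converge to $Z$ after translation. For large $n$ the polygon $Z_n$ is admissible and lies in the interior of $P_n$, a contradiction.
\end{proof}

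The \emph{pentagon joint} has incoming exponents $\gamma_1,\gamma_2$ with $|m(\gamma_1)\wedge m(\gamma_2)|=1$, outgoing exponents $\gamma_1,\gamma_1+\gamma_2,\gamma_2$, and all weights equal to one. It satisfies $O=\Scat(I)$.

\begin{lemma}[The pentagon has no defect]\label{lem:pentagon}
Every tight set for the pentagon joint has corrected area zero.
\end{lemma}

\begin{proof}
Use $\gamma_1,\gamma_2$ as coordinates on the plane of gradients. For $x\in\RR^2$ take the rectangle $[x_1-\ell(x_2),x_1]\times[x_2-\ell(x_1),x_2]$. Cut from its lower left corner an isosceles triangle with legs of length
\[
\log\frac{(1+e^{x_1})(1+e^{x_2})}{1+e^{x_1}+e^{x_2}} ,
\]
and call the resulting pentagon $\Pi(x)$. Direct substitution shows that each of its five sides has exactly the required length. The derivative of the area of a polygon with respect to a support number is the length of the corresponding side. Since $\Phi'=\ell$, it follows that $A(\Pi(x))$ is constant in $x$. Letting $x_1,x_2\to-\infty$ shows that the constant is zero. So it is enough to prove that every tight set $P$ is one of the $\Pi(x)$.

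Define $T_x(e)=d_x\,h_{\Pi(x)}(e)$. Consecutive vertices of $\Pi(x)$ are related by area-preserving shears. Hence $T_x$ is continuous, and it is linear of determinant one on each of the five cones between the rays. It induces a covering of the circle of directions. This has degree one, since $T_x$ tends to the identity as $x_1,x_2\to-\infty$. Thus $T_x$ is a homeomorphism of the plane.

Put $h=h_P-h_{\Pi(x)}$. We claim that $h\circ T_x^{-1}$ is convex, and that it fails to be differentiable along the image of any of the five rays on which $h\neq0$. Convexity inside each cone is clear. For $\zeta\in\RR^2$ let $k_\zeta(e)=\langle T_x(e),\zeta\rangle$. This is the derivative of $h_{\Pi(x)}$ in the direction $\zeta$, and $k_\zeta\circ T_x^{-1}$ is linear. Fix a ray and choose $\zeta$ with $k_\zeta=h$ on it. Let $y_P$ and $y_\Pi$ be the values of its exponent on the corresponding faces of $P$ and $\Pi(x)$. The jump of $h_{\Pi(x)}$ across the ray is $\ell(y_\Pi)$. Differentiating, the jump of $k_\zeta$ is $\ell'(y_\Pi)(y_P-y_\Pi)$. So $h-k_\zeta$ has jump at least
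\[
\ell(y_P)-\ell(y_\Pi)-\ell'(y_\Pi)(y_P-y_\Pi).
\]
This is non-negative, and it is positive unless $y_P=y_\Pi$. As $h-k_\zeta$ vanishes on the ray, its jump is unchanged by $T_x$. This proves the claim. We may therefore write $h\circ T_x^{-1}=h_K$ for a non-empty compact convex set $K$.

The function $\rho(x)=\min_{|e|=1}(h_P-h_{\Pi(x)})(e)$ tends to $-\infty$ at infinity, because $x\in\Pi(x)$. Choose $x$ maximising it. Tightness gives $\rho(x)\leq0$. For $\zeta\in K$ we have $h-k_\zeta\geq0$, and on the unit circle
\[
h_P-h_{\Pi(x+\epsilon\zeta)}=(1-\epsilon)h+\epsilon(h-k_\zeta)+O(\epsilon^2).
\]
If $\rho(x)<0$, or if $\zeta$ is interior to $K$, this contradicts maximality. So $h\geq0$, which means $0\in K$, and $K$ has empty interior. The support function of such a set is differentiable wherever it is non-zero. By the claim $h$ vanishes on all five rays. It is non-negative and convex on each cone between them, so $h=0$ and $P=\Pi(x)$.
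\end{proof}

All the joints we need can be broken into these two kinds. Call a joint \emph{resolvable} if there is a sequence of plane diagrams $\fE_n$, each agreeing with the joint outside a compact set, such that:
\begin{enumerate}
\item[(a)] the numbers of edges and walls, and the weights, are bounded;
\item[(b)] the exponents approach a fixed finite set of non-empty sums of incoming exponents of the joint;
\item[(c)] for each $R$ the $R$-defect of $\fE_n$ tends to zero.
\end{enumerate}
Dilating $\fE_n$ changes none of its joints, so we may make the compact set as small as we like.

\begin{proposition}[Scattering is resolvable]\label{prop:resolve}
Let $I$ be a finite collection of walls whose slopes $m$ and weighted slopes $wm$ lie in $\ZZ^2$. For every finite $O\subset\Scat(I)$ the joint $(I,O)$ is resolvable.
\end{proposition}

\begin{proof}
We start with two observations. First, if $(I,O)$ is resolvable and $O'\subset O$, then $(I,O')$ is resolvable. We simply end the unwanted walls far from the origin. By Lemma~\ref{lem:straight} this adds no defect.

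Second, let $\fE$ be a plane diagram whose joints are resolvable and whose exponents are sums of those in $I$. Suppose that its unbounded edges, translated to the origin, add up to $(I,O)$. Then $(I,O)$ is resolvable. To see this, resolve the joints of $\fE$ inside small disjoint discs. For each unit vector $e$, cut the unbounded edges of direction $e$ along a distant transversal. Join the cut points to $ne$ by segments, and continue from $ne$ along $\RR_{\geq0}e$. On the new segments rotate the slopes so that they are parallel to the segments, keeping the weights and the dependence on $\omega$. For large $n$ no new crossings appear. The new joints converge to straight ones with equal incoming and outgoing walls, so Lemma~\ref{lem:straight} applies.

By the first observation we may assume that $O$ consists of all walls of complexity at most $k$ in $\Scat(I)$. We use induction on $k$. Extend the walls of $I$ to lines, and translate them to $\{Q\mid m_i\wedge Q=b_i\}$, with the $b_i$ linearly independent over $\mathbb{Q}$. Scatter these lines, keeping only walls of complexity at most $k$. We obtain a finite diagram whose unbounded edges add up to $(I,O)$~\cite[\S1.4]{GPS}. Its slopes and weighted slopes lie in $\ZZ^2$. By the second observation it is enough to resolve its joints.

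A wall with exponent $\sum d_l\gamma_l$ lies on the line $(\sum d_lm_l)\wedge Q=\sum d_lb_l$. If it passes through the intersection of the lines $i$ and $j$, then independence of the $b_l$ forces $d_l=0$ for $l\neq i,j$. So it is one of those two lines, or it starts at that point. Hence every joint is of one of two types. Either its incoming walls are exactly two of the original lines, or at most one incoming wall has complexity one.

At a joint of the second type, each new wall involves an incoming wall of complexity at least two. Its complexity relative to that joint is therefore at most $k-1$. Such joints are resolvable by induction, and they do not occur when $k=1$.

It remains to treat the case where $I$ consists of two non-parallel walls $(m_1,w_1)$ and $(m_2,w_2)$. Let $D=|m_1\wedge m_2|$. Replace the lattice by $\ZZ m_1+\ZZ m_2$, the determinant by $\wedge/D$, and every weight $w$ by $Dw$. This changes neither scattering nor barriers, and it multiplies corrected areas by $D$. The weights $Dw_1$ and $Dw_2$ are integers, so we may split the two walls into walls of weight one. Perturb this collection as above. Joints of the second type are again resolvable by induction. Joints of the first type are now pentagons, with the middle wall omitted if $k=1$. They are resolvable by Lemma~\ref{lem:pentagon} and the first observation.
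\end{proof}

\section{Counting area}

A barrier $c$ has a Monge--Amp\`ere measure $\mu_c$ on $B_0$, given in a chart by $\mu_c(E)=\area\partial c(E)$. For its basic properties see~\cite[Chapter 1]{Gutierrez}. We extend it to $B$ by setting
\[
\mu_c(\{s\})=\area\partial c(s)-\tfrac12y_+^2 .
\]
Here we work in the cut chart, and $y_-$ and $y_+$ are the left and right derivatives of $c(u,0)$ at $u=0$.

\begin{lemma}[The total mass]\label{lem:mass}
A barrier of class $\omega$ satisfies $\mu_c(B)=\omega^2/2$.
\end{lemma}

\begin{proof}
In dimension two $\mu_c$ is quadratic in $c$. By polarisation it is defined, as a signed measure, for all functions which are locally differences of convex functions. Let $\mu'_c$ be the Monge--Amp\`ere measure computed in a cut chart. We claim that $\mu_c-\mu_c'$ is the measure
\[
-d\big(\tfrac12y^2\,1_{u>0}\big)
\]
on the line $v=0$, where $y=\partial_uc(u,0)$. At $s$ this is the definition. Along $u>0$ suppose first that $c$ is convex in both charts. The slice of the gradient image at level $y$ is longer by $y$ in the cut chart, so the claim follows from Fubini's theorem. A function which is convex in one chart becomes locally convex in both after adding a large multiple of $|v|$. The general case follows by polarisation.

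Adding a compactly supported difference of convex functions does not change the total Monge--Amp\`ere mass in a plane chart, as one sees by mollifying and integrating by parts. Nor does it change the integral of the derivative above. Using a partition of unity which is locally constant near $\Delta$, we conclude that $\mu_c(B)$ depends only on $\omega$. Now apply~\eqref{eq:square}.
\end{proof}

Regard the points of $\Delta$ as vertices of the diagram. By Lemma~\ref{lem:cut} their joints are straight, with $O=I$. For an open edge $\fe$ put $A_\fe(c)=\mu_c(\fe)-\int\kappa_\fe\,dy$, where $y$ runs over the range of slopes of $c|_\fe$. Here we use the affine structure of $B_0$ and the true walls.

\begin{proposition}[Each singularity costs $\pi^2/6$]\label{prop:balance}
Let $c$ be a barrier of class $\omega$ for a diagram $\fE$. Then
\[
\sum_{\text{vertices }Q}A(\partial c(Q))+\sum_{\text{edges }\fe}A_\fe(c)+\mu_c(B\setminus\fE)=\frac{\omega^2}{2}-4\pi^2 .
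\]
\end{proposition}

\begin{proof}
At $s\in\Delta$, leaving aside the walls of $\fE$ which pass through $s$, identity $(*)$ gives
\[
A(\partial c(s))=\area\partial c(s)-\Phi(y_+)+\Phi(y_-)=\mu_c(\{s\})+\Phi(y_-)+\Phi(-y_+)-\frac{\pi^2}{6}.
\]
The terms $\Phi(y_-)$ and $\Phi(-y_+)$ are those belonging to the two initial walls, viewed as outgoing walls. By~\eqref{eq:flux}, every term $w\Phi$ at a vertex now cancels against the term from the same end of the same wall in some $A_\fe(c)$. What remains is $\mu_c(B)-24\cdot\pi^2/6$, and Lemma~\ref{lem:mass} finishes the proof.
\end{proof}

\begin{proposition}[Spare mass lets barriers deform]\label{prop:open}
Let $\fE$ be a diagram with a barrier of class $\omega$. Let $R$ bound both $|\omega|$ and the Lipschitz constant of Lemma~\ref{lem:tools}. If the $R$-defect of $\fE$ is less than $\omega^2/2-4\pi^2$, then $\fE$ has a barrier in every class near $\omega$.
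\end{proposition}

\begin{proof}
Fix $Q\in B$ and make it a vertex, which adds no defect. Let $c=c_Q$ be the supremum of all barriers of class $\omega$ vanishing at $Q$. It is a barrier by Lemma~\ref{lem:tools}. Consider a small closed disc which misses $Q$ and has centre $q$. There is no barrier $b$ on this disc with $b(q)=c(q)$ and $b<c$ on the boundary. Otherwise we could enlarge $c$ by replacing it with $\max(c,b+\epsilon)$ on the disc. We apply this three times.

Away from the diagram, almost every gradient of $c$ in a small disc belongs to an affine function which touches $c$ at only one point. Such an affine function could serve as $b$. Hence $\mu_c(B\setminus\fE)=0$.

On an edge $\fe$, all but countably many slopes $y$ of $c|_\fe$ are attained at just one point $q$. Suppose that the slice of $\partial c(q)$ at such a level is longer than $\kappa_\fe(y)$, and let $\xi$ be its midpoint. Then $\xi+\frac12\kappa_\fe(y)|v|$ could serve as $b$. So this does not happen, and integrating over $y$ gives $A_\fe(c)\leq0$.

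At a vertex $q\neq Q$, an admissible set $P$ in the interior of $\partial c(q)$ would give $b(x)=c(q)+h_P(x-q)$. Hence $\partial c(q)$ is tight.

Proposition~\ref{prop:balance} now shows that $A(\partial c(Q))$ exceeds the $R$-defect at $Q$. So $\partial c(Q)$ is not tight, and its interior contains a strictly admissible set $P$. On a small disc $D_Q$ about $Q$ put $b_Q(x)=h_P(x-Q)+\epsilon$. For small $\epsilon>0$ we have $b_Q<c_Q$ on $\partial D_Q$, and $b_Q>c_Q$ on an open neighbourhood $W_Q\subset D_Q$ of $Q$.

Choose $Q_1,\dots,Q_n$ so that the $W_{Q_j}$ cover $B$. Let $\bar c$ be the average of the $c_{Q_j}$, and on $D_{Q_j}$ put
\[
f_j=\frac1n\Big(b_{Q_j}+\sum_{i\neq j}c_{Q_i}\Big).
\]
Then $f_j>\bar c$ on $W_{Q_j}$ and $f_j<\bar c$ on $\partial D_{Q_j}$. So near each point of $\partial D_{Q_j}$ the function $f_j$ lies strictly below some other $f_i$. Moreover the jumps of $f_j$ exceed the required ones by a fixed positive amount, because $P$ was strictly admissible.

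Now take $\omega'$ near $\omega$. Using its representative in one chart, regard $f_j$ as a function of class $\omega'$ on $D_{Q_j}$. Both of the strict inequalities above persist. So each $f_j$ is still a barrier, and $\max_jf_j$ is locally a maximum of barriers. It is a barrier of class $\omega'$ on $B$.
\end{proof}

We also need a place to start.

\begin{lemma}[A function on which all walls decay]\label{lem:psi}
There is a Lipschitz function $\psi$ of class $\lambda$, locally uniformly convex on $B_0$ and with jump bounded below across the edges of $\cP$, with the following property. For every wall of $\fD$ with exponent $\gamma$, and every point $q\in B_0$ on it, we have $\gamma<0$ on $\partial\psi(q)$. This property also holds for any function of class $\lambda$ which is locally convex on $B_0$ and equal to $\psi$ near $\Delta$.
\end{lemma}

\begin{proof}
Give generic heights close to $0$ to the vertices of $\cP$, and generic heights close to $-1$ to the points of $\Delta$. On each polygon let $g$ be the largest convex function not exceeding these heights. Then $g$ is continuous on $B$, and its domains of linearity form a triangulation. Let $g'$ be the sum of the squares of the barycentric coordinates of this triangulation. For small $\epsilon>0$ the function $\psi=\varphi+\epsilon g+\epsilon^2g'$ is uniformly convex on each triangle and has positive jump across each edge.

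At $s\in\Delta$ we have $y_-<0<y_+$, so the exponents of both initial walls start out negative. By convexity the value of an exponent on supporting jets does not increase along its wall, including when the wall passes through $\Delta$. The exponent of a new wall is a sum of incoming exponents, each of which is negative on the whole of $\partial\psi$ at that point. The claim follows by induction on the generation of the wall. This argument used only convexity and the behaviour near $\Delta$.
\end{proof}

\begin{theorem}[Barriers exist]\label{thm:exist}
For every $\omega\in\cK$ the diagram $\fD$ has a barrier of class $\omega$.
\end{theorem}

\begin{proof}
Fix $d$. By Proposition~\ref{prop:resolve} every joint of $\fD_d$ in $B_0$ is resolvable. Let $\fE_n$ be the diagram obtained by inserting the $n$th resolution of each joint inside a disc of radius $1/n$.

We first show that there is a $t_0$ such that $t_0\lambda\in\cK$ and $\fE_n$ has a barrier of class $t_0\lambda$ for all large $n$. Outside a small neighbourhood of $\Delta$, divide the edges of $\fE_n$ into a bounded number of segments, each lying in one of a fixed finite set of discs in $B_0$. For each segment multiply the distance from its line by a fixed non-negative cutoff function equal to one on the disc. Let $g_n$ be the sum of these products. The $g_n$ are uniformly Lipschitz and their Hessians are uniformly bounded below.

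For small $\epsilon$, independent of $n$, the function $\psi+\epsilon g_n$ is therefore locally convex. Its jump across every edge of $\fE_n$ is bounded below by a positive constant. By Lemma~\ref{lem:psi}, condition (b) and upper semicontinuity of $\partial\psi$, the exponents of $\fE_n$ are negative on its supporting jets when $\epsilon$ is small and $n$ is large. Now multiply this function by $t$. Its jumps grow linearly in $t$. The required jumps stay bounded, by (a) and because $\ell\leq\log2$ on negative numbers. So any large $t_0$ will do.

The segment from $t_0\lambda$ to $\omega$ lies in $\cK$. Choose $R$ for this segment by Lemma~\ref{lem:tools}. For large $n$ the $R$-defect of $\fE_n$ is less than the minimum of $\omega'^2/2-4\pi^2$ over $\omega'$ in the segment. The set of classes in the segment for which $\fE_n$ has a barrier is then non-empty, closed by Lemma~\ref{lem:tools}, and open by Proposition~\ref{prop:open}. So it contains $\omega$.

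Normalise these barriers at a point and let $n\to\infty$ along a subsequence. The limit is a barrier for $\fD_d$, since each interior point of an edge eventually lies outside the discs. Finally let $d\to\infty$ along a subsequence.
\end{proof}

\section{Bounding broken lines}

\begin{lemma}[A barrier bounds broken lines]\label{lem:broken}
Let $c$ be a barrier for $\fD$, let $Q$ be generic and let $\xi\in\partial c(Q)$. For every $p$ of degree $k$ and every tangent vector $m$ at $Q$,
\[
\sum_{\fb:\,p\to Q,\ m_Q(\gamma_\fb)=m}a_\fb\,e^{\gamma_\fb(\xi)}\leq e^{kc(p)} .
\]
\end{lemma}

\begin{proof}
Develop a segment of a broken line into the plane. For fixed $\omega$ its exponent has the form $\xi\mapsto k\xi(p')+\text{constant}$, and the segment moves directly away from $p'$. By convexity, the value of this exponent on supporting jets of $c$ does not increase along the segment.

It is enough to bound finite subsums. We prove the bound for any finite family of broken lines from $p$ which avoid vertices after leaving $p$ and have a common endpoint and final slope, and for any supporting jet at the endpoint. We use induction on the total number of bends in the family. If there are none, the family has at most one member and the bound follows from the first paragraph.

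Otherwise trace the lines backwards. They coincide until we reach the first point $x$ at which one of them bends. Take $d$ so large that all walls used by the family lie in $\fD_d$, and let $(\gamma_j,w_j)$ be the walls of $\fD_d$ through $x$. The integers $N_j$ are the same for all members of the family. They are also the same before and after the bend, since bending adds a vector parallel to the wall.

The barrier condition gives a segment in $\partial c(x)$. Let $\xi_-$ and $\xi_+$ be its ends, belonging to the earlier and the later side of the wall. Put $X_j=e^{\gamma_j(\xi_\pm)}$. If $\gamma$ is the exponent of a member of the family on either side of $x$, then
\[
\gamma(\xi_-)-\gamma(\xi_+)=\sum_jN_j\log(1+X_j).
\]
Group the lines according to their choice of $(n_j)$ at $x$, and write $\fb'$ for the part of $\fb$ before $x$. We obtain
\[
\sum_\fb a_\fb e^{\gamma_\fb(\xi)}\leq\sum_\fb a_\fb e^{\gamma_\fb(\xi_+)}
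=\sum_{(n_j)}\ \prod_j\binom{N_j}{n_j}\frac{X_j^{n_j}}{(1+X_j)^{N_j}}\ \sum_{\fb'}a_{\fb'}e^{\gamma_{\fb'}(\xi_-)} .
\]
Within each group the lines $\fb'$ are distinct, have a common final slope, and have fewer bends in total than the original family. So each inner sum is at most $e^{kc(p)}$. The coefficients in front of them add up to at most one.
\end{proof}

For $Q$ generic or rational, let $\cU_Q$ be the interior of the set of real jets at which all the series $\vartheta_p^Q$ converge. These series have non-negative coefficients. Hence $\cU_Q$ is convex, and the series define holomorphic functions on the tube over $\cU_Q$.

\begin{theorem}[The mirror converges]\label{thm:converge}
The projection of $\cU_Q$ to $N_\RR$ contains $\cK$. Every $\alpha_{pq}^r$ converges absolutely and locally uniformly on $\cT$.
\end{theorem}

\begin{proof}
Let $\omega\in\cK$, and choose $\epsilon>0$ with $\omega-\epsilon\lambda\in\cK$. By Theorem~\ref{thm:exist} there is a barrier $c'$ of this class. Fix a small disc in $B_0$ and a cutoff function $\chi$, supported in a chart of $B_0$ and equal to one on the disc. For every sufficiently small affine function $\eta$, Lemma~\ref{lem:psi} applies to $\psi+\chi\eta$. Adding a positive multiple of this function to a barrier does not decrease its jumps and does not increase the required jumps. So
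\[
c_\eta=c'+\epsilon(\psi+\chi\eta)
\]
is a barrier of class $\omega$.

Let $Q$ be a generic point of the disc and let $\xi_Q\in\partial c_0(Q)$. Then $\xi_Q+\epsilon\eta\in\partial c_\eta(Q)$. Given $m$, choose $\eta$ vanishing at $Q$, with gradient of a fixed small length in the direction of $m$. Lemma~\ref{lem:broken} gives
\[
\sum_{m_Q(\gamma_\fb)=m}a_\fb e^{\gamma_\fb(\xi_Q)}\leq C^ke^{-\delta|m|},
\]
where $C$ and $\delta>0$ do not depend on $Q$, $p$ or $m$. The possible slopes $m$ lie in a translate of $\Lambda$. Summing over them, we see that all $\vartheta_p^Q$ converge on a ball of jets of class $\omega$ about $\xi_Q$. The radius of the ball and the bounds on it are independent of $Q$. The jets $\xi_Q$ are bounded, so by Fatou's lemma the same holds at rational points.

The convex set on which the series converge thus contains a ball over each point of $\cK$. Its interior therefore projects onto a set containing $\cK$. Finally
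\[
\alpha_{pq}^r(\omega)\,z^{\gamma_r}(\xi)\leq\vartheta^r_p(\xi)\,\vartheta^r_q(\xi)<\infty
\]
for $\xi\in\cU_r$ over $\omega$. A series of exponentials with non-negative coefficients which converges at the vertices of a simplex converges uniformly on the tube over that simplex.
\end{proof}

This proves part (1) of the Main Theorem. It has a simple numerical consequence. Let $\beta\in N$ lie in the positive cone, and let $a_n$ be the coefficient of $e^{-n\beta\cdot\tau}$ in a structure constant. Taking $\omega$ proportional to $\beta$ gives $\limsup\frac1n\log a_n\leq4\pi\sqrt{\beta^2/2}$. This is the growth rate of the Yau--Zaslow numbers, which count rational curves on $K3$ surfaces~\cite{BL}.

\section{Recognising the surfaces}

We now know that $\cR$ is a holomorphic family of algebras over $\cT$. Far from the cusp it is not yet clear that its fibres are even finitely generated. We will compare $\cR$ with the universal family of $K3$ surfaces, starting from what is known at the cusp.

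Write $\tau=\tau_0-\lambda\log t$, with $\tau_0$ in an affine hyperplane transverse to $\lambda$. Similarly write a jet at $Q$ as $\xi_0-(\log t)\varphi$, and multiply $\vartheta_p$ by $t^{k\varphi(p)}$. The structure constants and the expansions $\vartheta_p^Q$ then become power series in $t$. We write $z_1,z_2$ for monomials of degree zero whose slopes form an oriented basis of $\Lambda$.

\begin{theorem}[The formal family]\label{thm:formal}
\leavevmode
\begin{enumerate}
\item Over $\CC[\![t]\!]$ the algebra $\cR$ is the section ring of an ample line bundle $L$ on a flat projective family. The generic fibre is a smooth $K3$ surface. The central fibre is the union of the toric surfaces of the polygons of $\cP$. The family is locally toric except at the $24$ zeros of the initial wall functions.
\item To each order in $t$, the expansions at $Q$ define an open embedding of a torus. At $t=0$ this is the open orbit of one component. There is a generator $\Omega$ of the relative dualising sheaf which equals $d\log z_1\wedge d\log z_2$ in all these charts.
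\item In an analytic family with this completion, let $T$ be the class of the compact torus in such a chart. Tropical one-cycles $\beta$ lift to two-cycles, and this identifies $T^\perp/T$ rationally and isometrically with the dual of $H^1(B,\iota_*\Lambda^\vee)$. For suitable orientations
\[
\int_T\Omega=(2\pi i)^2,\qquad\frac1{2\pi i}\int_\beta\Omega\equiv\langle\tau,\beta\rangle\pmod{\pi i\ZZ}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) and (2) see~\cite{GS} and~\cite{GHS}. The gluing data are $e^{\tau_0}$. The period formula is~\cite[Theorem 1.7]{RS}. Its Ronkin term vanishes by~\cite[Proposition 1.6]{RS}, since all walls have non-zero slope. For the intersection form see~\cite{Ruddat}.
\end{proof}

By Theorem~\ref{thm:converge} these power series converge for $|t|<1$, when $\tau_0\in\cT$ and $\re\xi_0\in\cU_Q$. By Nakayama's lemma $\cR$ is finitely generated over the ring of germs at a point $(\tau_0,0)$. So it defines a projective analytic family near that point, whose fibres for $t\neq0$ are smooth $K3$ surfaces. These parameters fill a connected open set $V\subset\cT$. Over the field of meromorphic functions on $V$, the algebra $\cR$ is the section ring of this family.

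Normalise the two-form $\Omega$ of this family by its period over $T$. For small $t$ the expansions at $Q$ give a holomorphic map $j_Q$ to the family, and
\begin{equation}\label{eq:form}
j_Q^*\Omega=d\log z_1\wedge d\log z_2 ,
\end{equation}
because this holds to every order in $t$.

Mark the family over $V$. By Theorem~\ref{thm:formal} the periods over $T^\perp$ are affine functions of $\tau$. The remaining period is determined by $\Omega^2=0$. So the period vector is a polynomial $\Omega(\tau)$, and
\begin{equation}\label{eq:im}
(\im\Omega(\tau))^2=4\pi^2(\re\tau)^2 .
\end{equation}
It therefore embeds all of $\cT$ as an open subset of the period domain of $L^\perp$. By the Torelli theorem and the surjectivity of the period map~\cite{Huybrechts}, the family over $V$ extends to a family $(\cX,L,\Omega)$ over $\cT$. Its fibres are $K3$ surfaces with rational double points, $L$ is relatively ample, and locally on $\cT$ there is a simultaneous resolution.

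\begin{theorem}[Theta functions form a basis everywhere]\label{thm:basis}
The algebra $\cR$ is isomorphic over $\cT$ to the section ring of $(\cX,L)$.
\end{theorem}

\begin{proof}
Let $F$ be the field of meromorphic functions on $\cT$. We first construct the isomorphism over $F$. The two algebras become isomorphic over the field of meromorphic functions on $V$. So $\Proj\cR_F$ is a $K3$ surface over $F$.

The form $\Omega$ on $\Proj\cR_F$ is defined over $F$. Indeed, pull back any non-zero regular two-form defined over $F$ by $j_Q$, and divide by $d\log z_1\wedge d\log z_2$. By~\eqref{eq:form} and analytic continuation the quotient is independent of $z_1,z_2$, so it lies in $F$. A very general fibre has Picard rank one, so by the Torelli theorem it has no non-trivial automorphism fixing $\Omega$. The isomorphism of surfaces preserving $\Omega$ is therefore unique, and it descends to $F$. The line bundles are then isomorphic over $F$, since the Picard group injects under field extension.

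We may now regard the $\vartheta_p$ as meromorphic sections on $\cX$. For each rational point $r$, the map $j_r$ extends meromorphically to the part of the tube over $\cU_r$ which lies above $\cT$.

Let $Z\subset\cT$ be an irreducible hypersurface. For a homogeneous element $f\in\cR_F$ let $\nu(f)$ be its order of vanishing along $\cX|_Z$. Let $\nu_r(f)$ be the order of vanishing of its expansion at $r$ along the preimage of $Z$. Near a general point of $Z$, lift $j_r$ to a simultaneous resolution. The lift is holomorphic at a general point of the preimage of $Z$. By~\eqref{eq:form} it is a local isomorphism there, in the variables $(\tau,z_1,z_2)$. Hence $\nu$ and $\nu_r$ agree on ratios of elements of equal degree. It follows that there is an integer $e_r$ with
\[
\nu_r(f)=\nu(f)+e_r\deg f .
\]

Let $r$ and $r'$ be rational points, and choose $k$ so that both lie in $B(\frac1k\ZZ)$. All expansions of theta functions are holomorphic, and~\eqref{eq:dual} gives $\nu_r(\vartheta_r)=0$. Thus $\nu_r(\vartheta_r)\leq\nu_{r'}(\vartheta_r)$, which means $e_r\leq e_{r'}$. By symmetry all the $e_r$ are equal to one integer $e_Z$.

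For a fixed $r$ of degree one we have $e_Z=-\nu(\vartheta_r)$, so the divisor $\sum e_ZZ$ is locally finite. As $\cT$ is convex, it is the divisor of a meromorphic function. Multiplying our isomorphism in degree $k$ by the $k$th power of this function, we may assume that $\nu=\nu_r$ for all $r$ and all $Z$.

Now $\nu(\vartheta_p)\geq0$. Conversely suppose that $f=\sum f_p\vartheta_p$ has $\nu(f)\geq0$. By~\eqref{eq:dual} each $f_r$ is a Laurent coefficient of the expansion of $f$ at $r$, so it has no pole along $Z$. Hence the matrix comparing the $\vartheta_p$ of degree $k$ with a local basis of sections of $L^k$ has no poles along any hypersurface, and neither has its inverse. Both are therefore holomorphic on $\cT$.
\end{proof}

Since $H^1(X_\tau,L^k)=0$, we may restrict to each fibre, and this proves part (2) of the Main Theorem. We can now return to the type II boundary. Its components adjacent to our cusp correspond to primitive isotropic vectors $f\in N$ with $f\cdot\lambda>0$. One approaches such a component along the rays $\tau+\RR_{\geq0}f$, where $\re\tau\cdot f>0$. Up to normalisation, $i\tau\cdot f/2\pi$ is the modulus of the elliptic double curve.

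\begin{corollary}[Convergence at the type II boundary]\label{cor:typeII}
The structure constants converge, and the theta functions form a basis, in a punctured neighbourhood of every point of every type II boundary divisor adjacent to the cusp.
\end{corollary}

\begin{proof}
If $\omega\cdot f>0$ then $(\omega+Rf)^2=\omega^2+2R\,\omega\cdot f$. So $\omega+Rf\in\cK$ for large $R$, locally uniformly in $\omega$.
\end{proof}

\section{Locating the boundary}

The structure constants are real when $\tau=\omega$ is real. So for $\omega\in\cK$ the surface $X_\omega$ has a complex conjugation $\sigma$, and by~\eqref{eq:form} the form $\Omega$ is real.

Fix $k\geq3$, so that $L^k$ is very ample, and fix a generic point $Q$. Let $\cU\supset\cU_Q$ be the interior of the set of real jets at which the $\vartheta_p^Q$ of degree $k$ converge. It is convex, and these series are positive on it. By Theorem~\ref{thm:basis} they define a real analytic map $j$ from the part of $\cU$ over $\cK$ to the real locus of $\cX$. On smooth fibres $j$ pulls $\Omega$ back to the standard area form on the plane of gradients.

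\begin{proposition}[The positive sphere]\label{prop:sphere}
For general $\omega\in\cK$ the image of $j$ in $X_\omega$ lies in a component $S_\omega$ of the real locus which is a sphere of area $\omega^2/2-4\pi^2$.
\end{proposition}

\begin{proof}
First take $\tau_0$ real and $t>0$ small. The non-negative parts of the toric components of the central fibre form a copy of $B$. This misses the $24$ non-toric points, where a monomial equals $-1$. In the toric local models it deforms to the set where all monomials are positive. We obtain a sphere $S$ which is a component of the real locus; see~\cite{AS}. It meets the torus $T$ transversally in one point. For small $t$ the map $j$ sends $\xi_0-(\log t)\varphi$ close to the positive part of an open orbit, and hence into $S$.

Orient $S$ by $\Omega$, and orient $T$ so that $T\cdot S=1$. We have $T^2=0$ and $S^2=-2$, so $T$ and $S$ span a unimodular lattice $H$. Conjugation fixes $H$. It negates $L$ and $\im\Omega$, and as $\omega$ varies these span a space of dimension $20$. So $\sigma=-1$ on $H^\perp$, and $\re\Omega\in H_\RR$. Put $a=\int_S\Omega>0$ and $b=\int_T\Omega=\pm4\pi^2$. Then $\Omega^2=0$ and~\eqref{eq:im} give
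\[
2ab+2b^2=(\re\Omega)^2=(\im\Omega)^2=4\pi^2\omega^2 .
\]
Since $\omega^2>8\pi^2$ we must have $b=4\pi^2$, and then $a=\omega^2/2-4\pi^2$.

The period vector is a polynomial, so these formulae for it hold throughout $\cK$. The action of $\sigma$ on the marked lattice of a smooth real fibre is locally constant, conjugates $\Omega$ and negates $L$. It is therefore always $1$ on $H$ and $-1$ on $H^\perp$. It remains to follow $S$ along a general path in $\cK$.

A fibre is singular when some class $\delta\perp L$ of square $-2$ is orthogonal to $\Omega$. Write $\delta=\delta_++\delta_-\in H\oplus H^\perp$. If $\delta_-=0$ then $\delta=\pm S$, which is impossible because $a>0$. If both parts are non-zero, then $\im\Omega\cdot\delta_-=0$ defines a hyperplane in $N_\RR$, while $\re\Omega\cdot\delta_+=0$ is either impossible or fixes the value of $\omega^2$. A general path avoids this locus. So it meets only fibres with one node, whose vanishing class $\delta$ lies in $H^\perp$.

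Near such a node the family is given by setting a real non-degenerate ternary quadratic form equal to a function of the parameter. Conjugation reverses the orientation of the vanishing sphere, so it acts on it by the antipodal map or by a reflection. In the first case the nearby smooth fibre has no real points near the node. In the second case these real points form an annulus around the equator of the vanishing sphere.

Suppose that this annulus lay in $S$. Then the equator would bound a disc in $S$. Together with a hemisphere, this disc would give an integral cycle $\varepsilon$ with $\varepsilon-\sigma\varepsilon=\pm\delta$. But $\varepsilon-\sigma\varepsilon$ is twice the component of $\varepsilon$ in $H^\perp$, whereas $\delta$ is primitive. So $S$ stays away from the node.

Hence $S$ continues along the whole path as an open and closed subset of the real locus. Its homology class does not change, since it is orthogonal to each vanishing class. The part of $\cU$ lying over the path is connected, so $j$ continues to map it into $S$.
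\end{proof}

\begin{theorem}[The domain is sharp]
The projection of $\cU$ to $N_\RR$ is exactly $\cK$.
\end{theorem}

\begin{proof}
The projection is convex and contains $\cK$ by Theorem~\ref{thm:converge}. If it is larger, then it contains a point $\omega_0$ of the boundary of $\cK$. Choose a closed ball $W$ about $\omega_0$ and a closed disc $D$ of gradients such that $W\times D$ lies in $\cU$, normalising jets to vanish at $Q$. The $\vartheta_p^Q$ of degree $k$ define a real analytic map from a neighbourhood of $W\times D$ to projective space. By Gabrielov's theorem~\cite{Gabrielov} there is an $n$ such that, for all $\omega\in W$, the fibres of its restriction to $\{\omega\}\times D$ have at most $n$ connected components.

For general $\omega\in W\cap\cK$ this restriction is an area-preserving local diffeomorphism into $S_\omega$. Its fibres are discrete, so they have at most $n$ points. Proposition~\ref{prop:sphere} gives
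\[
\area(D)\leq n\Big(\frac{\omega^2}{2}-4\pi^2\Big).
\]
The right hand side tends to zero as $\omega\to\omega_0$, a contradiction.
\end{proof}

This proves part (3) and completes the proof of the Main Theorem.

\section*{Future questions}

Three problems suggest themselves. The first is to continue the theta functions beyond $\cT$. The obstruction we found lies on the divisor where the sphere $S$ vanishes, and one would like to know the monodromy of the theta basis around it. Mizuno's results~\cite{Mizuno} suggest that along the type II boundary the basis should transform in a mock modular way.

The second is to allow the singularities of $B$ to collide at the vertices of $\cP$, as happens for the dual complex of a general type III degeneration. We expect the same domain, since the total charge is still $24$, but we have only treated focus-focus points on edges.

The third concerns higher dimensions. It is natural to guess that theta functions again converge until the positive real locus collapses. Our argument relies on the positivity of the wall functions, which fails for threefolds, so a new idea will be needed there.

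\end{document}
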